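\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{mathpazo}
\usepackage[colorlinks]{hyperref}

\title[Non-isomorphism of Hecke-von Neumann algebras]{Non-isomorphism of Hecke-von Neumann algebras of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\Nq}{\mathcal{N}_q}
\newcommand{\Fq}{\mathcal{M}_q}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\isom}{\cong}

\begin{document}

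\begin{abstract}
  Up to a finite-dimensional summand, the Hecke-von Neumann algebra $\Nq(W)$ of an irreducible right-angled Coxeter group with at least three generators is a $\mathrm{II}_1$ factor. We study how this factor depends on $q$. Under a simple condition on the Coxeter diagram, we show that it determines $q$ up to inversion. Among generic right-angled systems we classify these factors completely, for all values of the multiparameter. We also show that almost every Coxeter group, right-angled or not, has a continuum of pairwise non-isomorphic Hecke factors.
\end{abstract}

\maketitle

\section{Introduction}

A Coxeter group $W$ comes with a family of Hecke algebras $\CC_q[W]$, indexed by $q>0$ and passing through the group algebra at $q=1$. Each of them acts on $\ell^2(W)$ and generates a Hecke-von Neumann algebra $\Nq(W)$. These algebras provide the dimension theory for weighted $L^2$-cohomology \cite{DDJO}. For integer $q$ they describe the representation of a strongly transitive group on the chambers of a building.

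Suppose that $W$ is irreducible and right-angled, with at least three generators. Garncarek \cite{Gar} proved that $\Nq(W)$ is either a factor or the sum of a factor and $\CC$. Raum and Skalski \cite{RS} obtained a similar decomposition for multiparameters $q=(q_s)_{s\in S}$. We denote the factor summand by $\Fq(W)$. It does not change when a parameter is inverted.

This leaves the question of whether $\Fq(W)$ depends on $q$ at all; see \cite[Section 4]{CKL}. The evidence so far has suggested that it might not. The $*$-algebras $\CC_q[W]$ are all isomorphic \cite[Proposition 4.2]{CKL}. The known structural properties of $\Fq(W)$, such as those in \cite{Cas}, are not sensitive to $q$. If $W$ is a free product of copies of $\ZZ_2$, then $\Fq(W)$ is an interpolated free group factor \cite{Dyk}, and these have recently been shown to be all isomorphic \cite{OAI}. There are partial classification results for the corresponding $C^*$-algebras \cite{RSK}, but they rest on K-theory. As far as we know, no $W$ has been shown to have two non-isomorphic factors $\Fq(W)$.

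We prove that the factor typically retains all of the data used to define it. Two conditions on a right-angled system appear in the statement, both defined in Section~\ref{sec:coxeter}. The first is the existence of a \emph{visible} generator. It holds, for example, when the Coxeter diagram is a path with at least nine vertices. The second, being \emph{generic}, is an extension property which a random system has with probability tending to $1$.

\begin{maintheorem}[Theorems \ref{thm:single} and \ref{thm:generic}]
  Let $(W,S)$ and $(W',S')$ be irreducible right-angled Coxeter systems.
  \begin{enumerate}
  \item Suppose that both have a visible generator, and let $q,q'>0$. If $\Fq(W)$ and $\mathcal{M}_{q'}(W')$ are stably isomorphic, then $q'=q^{\pm1}$. In particular, the factors $\Fq(W)$ with $0<q\leq1$ are pairwise non-isomorphic.
  \item Suppose that both are generic, and let $q$, $q'$ be arbitrary multiparameters. Then $\Fq(W)$ and $\mathcal{M}_{q'}(W')$ are stably isomorphic if and only if there is an isomorphism of Coxeter systems $\varphi\colon S\to S'$ with $q'_{\varphi(s)}\in\{q_s,q_s^{-1}\}$ for all $s\in S$.
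  \end{enumerate}
\end{maintheorem}

The method also reaches beyond the right-angled case, with a weaker conclusion. For almost every Coxeter system, the algebras $\Nq(W)$ with $q\in[1/2,2]$ are factors, and only countably many of them lie in any one isomorphism class (Theorem~\ref{thm:general}).

The proofs rest on a numerical invariant. Consider the subfactors $A$ of a $\mathrm{II}_1$ factor $M$ which are equal to their relative bicommutants. Given two of them, $A$ and $B$, take the irreducible $A$-$B$ subbimodules of $L^2(M)$ and their dimensions over $B$. These dimensions change when $A$ or $B$ is amplified, but their ratios do not. The two spectral projections of a visible generator $s$ produce two such bimodules, and the ratio of their dimensions is $q_s$.

To compute the invariant we use Popa's intertwining and spectral gap arguments \cite{Po06,Po08} and the deformation of Ioana, Peterson and Popa \cite{IPP}. Locating commuting subalgebras by such methods goes back to Ozawa and Popa \cite{OP04}. It underlies the rigidity theorems for graph products in \cite{CDD,BCC,DV,HI}, which are the closest earlier work. Those theorems concern diffuse vertex algebras, while the vertex algebras of $\Nq(W)$ are two-dimensional. The separability argument behind Theorem~\ref{thm:general} is of the kind used by Connes \cite{Co80} and Ozawa \cite{Oz04}.

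Section~\ref{sec:coxeter} contains all the combinatorics we need, and the rest of the paper is analytic. In Section~\ref{sec:hecke} we decompose $\ell^2(W)$ as a bimodule over special subalgebras. The invariant is defined in Section~\ref{sec:pairs} and computed in Section~\ref{sec:description}, where the Main Theorem is proved. Section~\ref{sec:general} treats arbitrary Coxeter systems. In Section~\ref{sec:final} we explain why some condition on $W$ is needed, and give an application to buildings.

\section{Coxeter groups}
\label{sec:coxeter}

Let $(W,S)$ be a Coxeter system with $S$ finite and exponents $m(s,t)$. For $X\subseteq S$ we write $W_X$ for the special subgroup generated by $X$, and put
\begin{equation}
  X^\perp=\{s\in S : m(s,x)=2\text{ for all }x\in X\}.
\end{equation}
Thus $X\cap X^\perp=\emptyset$. Two sets $X$ and $Y$ are \emph{joined} if $Y\subseteq X^\perp$. A set is \emph{irreducible} if it spans a connected subgraph of the Coxeter diagram. It is \emph{large} if it is irreducible and has at least three elements. A \emph{triple} is a large set with exactly three elements. Every large set is the union of the triples it contains.

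Each double coset in $W_X\backslash W/W_Y$ has a unique shortest element $d$. Put $Z_d=X\cap dYd^{-1}$. The elements of $W_XdW_Y$ are then uniquely of the form $udu'$, where $u\in W_X$ is shortest in $uW_{Z_d}$ and $u'\in W_Y$, and
\begin{equation}\label{eq:lengths}
  \abs{udu'}=\abs{u}+\abs{d}+\abs{u'};
\end{equation}
see \cite[Proposition 2.23 and Lemma 2.25]{AB}.

In the rest of this section $(W,S)$ is right-angled. Conjugate generators are then equal, and the centralizer of $s$ is $\langle s\rangle\times W_{s^\perp}$ \cite[Lemma 2.2]{Gar}. Since $\abs{sd}>\abs{d}$ for $s\in X$, we get
\begin{equation}\label{eq:Zd}
  Z_d=\{s\in X\cap Y : d\in W_{s^\perp}\}.
\end{equation}

We call $X\subseteq S$ \emph{closed} if both $X$ and $X^\perp$ are large and $X^{\perp\perp}=X$. A generator $v$ is \emph{visible} if there are closed sets $X\subseteq Y$ such that
\begin{equation}
  X^\perp\cap Y=\{v\}.
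\end{equation}
For example, let $S=\{s_1,\dots,s_n\}$ with $n\geq9$, where $s_i$ and $s_j$ commute exactly when $\abs{i-j}\neq1$. The sets $X=\{s_1,s_2,s_3\}$ and $Y=\{s_1,\dots,s_5\}$ have $X^\perp=\{s_5,\dots,s_n\}$ and $Y^\perp=\{s_7,\dots,s_n\}$. They are closed, so $s_5$ is visible.

The system is \emph{generic} if for all disjoint $I,J\subseteq S$ with $\abs{I\cup J}\leq11$ there is a generator outside $I\cup J$ commuting with every element of $I$ and with no element of $J$. If each pair among $n$ generators is made to commute independently with probability $1/2$, a union bound shows that the system is generic with probability tending to $1$. Paley graphs of large order give explicit examples \cite{BEH}. A generic system is irreducible.

\begin{lemma}\label{lem:generic}
  Let $(W,S)$ be generic, and let $X\subseteq S$ have at most $9$ elements.
  \begin{enumerate}
  \item For every $s\notin X$ there is a triple which is joined to $X$ but not to $\{s\}$.
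  \item If $X$ is large, then it is closed.
  \item For every $v\in S$ there are a triple $R$ and a large set $Y\supseteq R$ with $\abs{Y}=5$ and $R^\perp\cap Y=\{v\}$. In particular, $v$ is visible.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (1), choose $a\in X^\perp$ not commuting with $s$, and then two distinct elements of $X^\perp$ not commuting with $a$. It follows that $X^{\perp\perp}=X$ and $\abs{X^\perp}\geq3$. For any two elements of $X^\perp$ there is a third one commuting with neither, so $X^\perp$ is irreducible. This gives (2). For (3), take a triple $R\subseteq v^\perp$ and a generator $w$ commuting with no element of $R\cup\{v\}$, and put $Y=R\cup\{v,w\}$.
\end{proof}

\begin{lemma}\label{lem:triples}
  Let $(W,S)$ and $(W',S')$ be generic. Suppose that $\beta$ is a bijection from the triples of $S$ to the triples of $S'$, such that $R_1$ and $R_2$ are joined if and only if $\beta(R_1)$ and $\beta(R_2)$ are. Then there is an isomorphism of Coxeter systems $\varphi\colon S\to S'$ with $\beta(R)=\varphi(R)$ for all $R$.
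\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:generic}(1), we have $R\subseteq R_1\cup R_2\cup R_3$ if and only if every triple joined to all the $R_i$ is joined to $R$. Hence $\beta$ preserves this relation.

  Fix $x\in S'$ and a triple $R=\{a_1,a_2,a_3\}$ with $x\in\beta(R)$. If each $a_i$ belonged to a triple $R_i$ with $x\notin\beta(R_i)$, then $\beta(R)$ would not be contained in $\bigcup_i\beta(R_i)$. So there is a generator $\pi(x)\in S$ such that $x\in\beta(R_0)$ for all triples $R_0\ni\pi(x)$. In the same way we get a map $\varphi\colon S\to S'$ such that $v\in\beta^{-1}(R')$ for all triples $R'\ni\varphi(v)$.

  Every triple containing $\varphi(\pi(x))$ thus contains $x$, which by genericity forces $\varphi(\pi(x))=x$. Symmetrically, $\pi\circ\varphi=\mathrm{id}$. Therefore $\varphi$ is a bijection and $\varphi(R)=\beta(R)$. Finally, in a generic system two distinct generators commute exactly when they lie in joined triples.
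\end{proof}

\section{Hecke-von Neumann algebras}
\label{sec:hecke}

Let $(W,S)$ be a Coxeter system. A \emph{multiparameter} is a tuple $q=(q_s)_{s\in S}$ of positive numbers, constant on conjugacy classes. A single number stands for a constant tuple. The Hecke algebra $\CC_q[W]$ has a basis $\{T_w\}$, with $T_w^*=T_{w^{-1}}$ and
\begin{equation}
  T_sT_w=
  \begin{cases}
    T_{sw} & \text{if $\abs{sw}>\abs{w}$,}\\
    T_{sw}+(q_s^{1/2}-q_s^{-1/2})T_w & \text{otherwise.}
  \end{cases}
\end{equation}
This basis is orthonormal for the trace $\tau(T_w)=\delta_{w,1}$, and $N=\Nq(W)$ is the von Neumann algebra generated in the GNS representation. So $L^2(N)=\ell^2(W)$. We write $N_X$ for the subalgebra generated by the $T_s$ with $s\in X$. It is a copy of $\Nq(W_X)$, and the conditional expectation $E_X$ onto it is the coordinate projection onto $\ell^2(W_X)$. If $X$ and $Y$ are joined, then $N_{X\cup Y}=N_X\otimes N_Y$.

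Suppose that $W$ is right-angled. Changing the sign of one $T_s$ gives an isomorphism with the algebra in which $q_s$ is inverted \cite{RS}. Moreover, $N$ is the graph product of the algebras $N_s$, so that
\begin{equation}\label{eq:amalgam}
  N=N_{S\setminus\{s\}}\ast_{N_{s^\perp}}(N_{s^\perp}\otimes N_s)
\end{equation}
for every $s\in S$ \cite{CF,Cas}. For irreducible $X$ the structure of $N_X$ is as follows.
\begin{enumerate}
\item[(a)] If $X=\{s\}$, then $N_X=\CC^2$, with minimal projections of traces $1/(1+q_s)$ and $q_s/(1+q_s)$.
\item[(b)] If $\abs{X}=2$, then $N_X$ is the sum of $\MM_2(L^\infty[0,1])$ and a finite-dimensional abelian algebra \cite[Theorem 1.1]{Dyk}.
\item[(c)] If $X$ is large, there is a central projection $z_X\in N_X$ such that $N_Xz_X=\Fq(W_X)$ is a non-amenable $\mathrm{II}_1$ factor, and $N_X(1-z_X)$ is finite-dimensional and abelian \cite[Theorem A]{RS}, \cite[Theorem 6.2]{CKL}.
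\end{enumerate}
If $q$ is a single number, the finite-dimensional summands in (b) and (c) have dimension at most $1$ \cite[Theorem 1.1]{Dyk}, \cite[Theorem 5.3]{Gar}. A diffuse algebra has no nonzero normal homomorphism to a finite-dimensional one. Hence $z_X\leq z_Y$ for large sets $X\subseteq Y$.

We now recall Popa's intertwining criterion \cite[Section 2]{Po06}. By an \emph{algebra over} a tracial von Neumann algebra $M$ we mean a von Neumann subalgebra $P$ of a corner $p\MM_n(M)p$, with unit $p$. Its commutant in this corner is denoted by $P'$. We call a bimodule \emph{finite} if it has finite dimension as a right module. For algebras $P$ and $Q$ over $M$, with units $p$ and $r$, let $L(P,Q)$ be the $P$-$Q$ bimodule of matrices $\xi=p\xi r$ with entries in $L^2(M)$. We write $P\prec Q$ if $L(P,Q)$ has a nonzero finite subbimodule. For a unital subalgebra $Q\subseteq M$ this is equivalent to each of the following conditions.
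\begin{itemize}
\item There is a nonzero positive element of finite trace in $p\MM_n(\langle M,e_Q\rangle)p$ commuting with $P$.
\item There are a normal $*$-homomorphism $\psi\colon P\to\MM_m(Q)$ and a nonzero partial isometry $V=Vp$ over $M$ with $\psi(a)V=Va$ for all $a\in P$.
\end{itemize}
In the second condition we always take $\psi(p)$ to be the support of $E_Q(VV^*)$. Then $\psi(P)\prec Q_0$ inside $Q$ implies $P\prec Q_0$ inside $M$, for any $Q_0\subseteq Q$ \cite[Remark 3.8]{Va08}.

The next lemma holds for arbitrary Coxeter systems. For graph products, decompositions of this kind appear in \cite{Ch}.

\begin{lemma}\label{lem:mackey}
  Let $X,Y\subseteq S$. The $N_X$-$N_Y$ bimodule $L^2(N)$ is the direct sum, over the shortest elements $d$ of the double cosets, of the bimodules
  \begin{equation}
    \HH_d=\ell^2(W_XdW_Y)\isom L^2(N_X)\otimes_{N_{Z_d}}L^2(N_Y),
  \end{equation}
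  where $T_s\in N_{Z_d}$ acts on $L^2(N_Y)$ as $T_{d^{-1}sd}$. If $P\subseteq p\MM_n(N_X)p$ and $p\HH_d^{\oplus n}$ has a nonzero finite $P$-$N_Y$ subbimodule, then $P\prec N_{Z_d}$ inside $N_X$.
\end{lemma}

\begin{proof}
  For $s\in Z_d$ we have $T_sT_d=T_dT_{d^{-1}sd}$, so $a\otimes b\mapsto aT_db$ is a well-defined bimodule map. By \eqref{eq:lengths} it sends the orthonormal basis $\{T_u\otimes T_{u'}\}$ onto the basis $\{T_{udu'}\}$.

  The commutant of the right action of $N_Y$ on $\HH_d$ contains the basic construction $\langle N_X,e_{N_{Z_d}}\rangle$. Its canonical trace restricts to the canonical trace of the latter, since the range of $e_{N_{Z_d}}$ is $1\otimes L^2(N_Y)$. So there is a trace-preserving conditional expectation onto the basic construction. Applied to the projection onto a finite subbimodule, it gives a nonzero positive element of finite trace commuting with $P$.
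\end{proof}

We say that an algebra $P$ over $N_X$ \emph{fills} $X$ if $P\not\prec N_Z$ inside $N_X$ for every $Z\subsetneq X$.

\begin{lemma}\label{lem:fill}
  Let $(W,S)$ be right-angled.
  \begin{enumerate}
  \item Suppose that $P\subseteq p\MM_n(N_X)p$ fills $X$. If $P\prec N_Y$, then $X\subseteq Y$, and each finite subbimodule of $L(P,N_Y)$ lies in the closed span of the spaces $T_dL^2(N_Y)^{\oplus n}$ with $d\in W_{X^\perp}$. Moreover,
    \begin{equation}\label{eq:commutant}
      P'\cap p\MM_n(N)p=\big(P'\cap p\MM_n(N_X)p\big)\otimes N_{X^\perp}.
    \end{equation}
  \item If $X$ is large, then $N_Xz_X$ fills $X$. In particular, its commutant in $z_XNz_X$ is $z_XN_{X^\perp}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) The closure of the projection of a finite subbimodule to $\HH_d^{\oplus n}$ is finite. By Lemma~\ref{lem:mackey} it is zero unless $Z_d=X$. By \eqref{eq:Zd} this equality means that $X\subseteq Y$ and $d\in W_{X^\perp}$, and then $\HH_d=T_dL^2(N_Y)$. If $a$ commutes with $P$, the closure of $aL^2(N_X)^{\oplus n}$ is a finite $P$-$N_X$ bimodule. So the entries of $a$ lie in $N_{X\cup X^\perp}=N_X\otimes N_{X^\perp}$, which gives \eqref{eq:commutant}.

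  (2) Suppose that $N_Xz_X\prec N_Z$ with $Z\subsetneq X$, and choose a triple $R\subseteq X$ not contained in $Z$. Since $N_Xz_X$ is a factor and $0\ne z_R\leq z_X$, we have $N_Rz_R\prec N_Z$. By Lemma~\ref{lem:mackey} and \eqref{eq:Zd}, it follows that $N_Rz_R\prec N_{Z'}$ for some $Z'\subseteq R\cap Z$. But $\abs{Z'}\leq2$, so $N_{Z'}$ is amenable, whereas $N_Rz_R$ is a non-amenable factor.
\end{proof}

\section{Commuting pairs of subfactors}
\label{sec:pairs}

Let $M$ be a tracial von Neumann algebra with separable predual. An algebra $A$ over $M$ is \emph{reflexive} if $A$ and $A'$ are $\mathrm{II}_1$ factors and $A''=A$. Here, as before, commutants are taken in the corner of $A$. We then call $(A,A')$ a \emph{pair}. It is a \emph{prime pair} if neither $A$ nor $A'$ is a tensor product of two $\mathrm{II}_1$ factors. A prime factor is non-amenable, and its amplifications are prime.

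Recall that $(fPf)'=fP'f$ for any algebra $P$ over $M$ and any projection $f$ in $P$ or in $P'$. Suppose that $P$ and $P'$ are $\mathrm{II}_1$ factors, and let $a\in P$ and $a'\in P'$ be nonzero projections. It follows that $P$ is reflexive if and only if its \emph{corner} $aPaa'$ is. We call two reflexive algebras \emph{equivalent} if they have corners which are conjugate by a partial isometry over $M$. Their commutants are then equivalent as well.

For reflexive $A$ and $B$ we define
\begin{equation}
  \QQ(A,B)=\left\{\frac{\dim_B\HH_1}{\dim_B\HH_2} : \HH_1,\HH_2\subseteq L(A,B)\text{ finite and irreducible}\right\}.
\end{equation}
This set is countable, since non-isomorphic irreducible subbimodules are orthogonal.

\begin{lemma}\label{lem:invariance}
  The set $\QQ(A,B)$ and the relation $A\prec B$ depend only on the equivalence classes of $A$ and $B$.
\end{lemma}

\begin{proof}
  It is enough to consider passing to corners. Let $a\in A$ be a nonzero projection. As $A$ is a factor, $\HH\mapsto a\HH$ is a bijection between the subbimodules of $L(A,B)$ and those of $L(aAa,B)$. It multiplies all $B$-dimensions by the normalized trace of $a$. Similarly, cutting by a projection of $B$ rescales all dimensions by a common constant.

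  Now let $a'\in A'$ be a nonzero projection. Since $A'$ is a factor, $L(A,B)$ embeds in a finite multiple of its subbimodule $a'L(A,B)=L(Aa',B)$. The two bimodules thus have the same irreducible subbimodules, up to isomorphism. The same applies to projections in $B'$.
\end{proof}

Our invariant is
\begin{equation}
  \QQ(M)=\bigcup\big\{\QQ(A,B) : (A,A')\text{ and }(B,B')\text{ are prime pairs over }M\big\}.
\end{equation}
Two $\mathrm{II}_1$ factors are \emph{stably isomorphic} if their tensor products with $\mathcal{B}(\ell^2)$ are isomorphic. Such an isomorphism induces a bijection between the classes of prime pairs, which preserves commutants, the relation $\prec$, and the sets $\QQ(A,B)$. Note also that finite-dimensional summands contain no pairs. Hence, if $S$ is large and right-angled, $\Nq(W)$ and $\Fq(W)$ have the same pairs.

\section{Description of the prime pairs}
\label{sec:description}

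In this section $(W,S)$ is right-angled, $q$ is any multiparameter, and $N=\Nq(W)$. We will use relative amenability, in the sense of Ozawa and Popa \cite{OP10}. While doing so we replace $N$ and all the $N_X$ by matrix algebras over them, so that a given reflexive algebra $A$ lies in a corner $pNp$.

For a subalgebra $Q\subseteq N$, the algebra $A$ is \emph{amenable relative to} $Q$ if $L^2(N)p$ is weakly contained in $L^2(N)\otimes_QL^2(N)p$ as an $N$-$A$ bimodule. This holds if $A\prec Q$. It also holds if there are a $Q$-$N$ bimodule $\KK$ and a net $\xi_i\in pL^2(N)\otimes_Q\KK$ such that
\begin{equation}\label{eq:criterion}
  \limsup_i\norm{x\xi_i}\leq\norm{x}_2,\qquad
  \limsup_i\norm{\xi_i}>0,\qquad
  \norm{a\xi_i-\xi_ia}\to0
\end{equation}
for all $x\in pNp$ and $a\in A$. These two facts are \cite[Remark 2.2 and Lemma 2.3]{Io15}. The conclusion there holds after cutting by a central projection of $A'$, and in our case $A'$ is a factor.

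\begin{lemma}\label{lem:intersection}
  If a reflexive algebra $A$ is amenable relative to both $N_X$ and $N_Y$, then it is amenable relative to $N_{X\cap Y}$.
\end{lemma}

\begin{proof}
  Write $\KK_Z=L^2(N)\otimes_{N_Z}L^2(N)$. The bimodule $L^2(N)p$ is weakly contained in $\KK_Xp=\KK_X\otimes_NL^2(N)p$, and hence in $\KK_X\otimes_N\KK_Yp$. By Lemma~\ref{lem:mackey} and \eqref{eq:Zd}, we have $\KK_X\otimes_N\KK_Y=\bigoplus_d\KK_{Z_d}$ with all $Z_d\subseteq X\cap Y$. This bimodule and its multiples are of the form $L^2(N)\otimes_{N_{X\cap Y}}\KK$. Weak containment thus provides a net as in \eqref{eq:criterion}.
\end{proof}

Let $A$ be reflexive, let $X$ be a minimal set with $A\prec N_X$, and let $(\psi,V)$ implement this relation. By minimality $\psi(A)$ fills $X$, and $X\neq\emptyset$ because $A$ is diffuse. The partial isometry $V$ conjugates the corner $AV^*V$ onto $\psi(A)VV^*$. Since $A'$ is a factor, Lemma~\ref{lem:fill}(1) shows that $A\prec N_Y$ if and only if $X\subseteq Y$. We call $X$ the \emph{support} of $A$. It depends only on the class of $A$.

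\begin{proposition}\label{prop:gap}
  Let $A$ be reflexive with support $X$. Then $A'$ is amenable relative to $N_{X^\perp}$. If $A'$ is non-amenable, then $X^\perp\neq\emptyset$ and $A'\not\prec N_X$.
\end{proposition}

\begin{proof}
  Fix $s\in X$, and write the decomposition \eqref{eq:amalgam} as $N=N_1\ast_QN_2$. We have $A\not\prec N_1$. We also have $A\not\prec N_2$, since $N_2$ is a finitely generated module over $Q\subseteq N_1$.

  The deformation of \cite{IPP} consists of a tracial algebra $\tilde N\supseteq N$ and automorphisms $\theta_t$ of $\tilde N$, converging pointwise to the identity as $t\to0$. It has the following properties; see \cite[Section 2]{Io15} and \cite[Theorem 3.1]{IPP}.
  \begin{itemize}
  \item As an $N$-$N$ bimodule, $L^2(\tilde N)\ominus L^2(N)$ is of the form $L^2(N)\otimes_Q\KK$.
  \item The map $E_N\theta_t$ is a positive contraction of $L^2(N)$.
  \item If $A\not\prec N_1$ and $A\not\prec N_2$, then for each $t\in(0,1)$ the infimum of $\tau(\theta_t(u)u^*)$ over the unitaries $u\in A$ is $0$.
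  \end{itemize}
  We may therefore choose unitaries $u_t\in A$ with $\norm{E_N\theta_t(u_t)}_2\to0$. Put $\xi_t=\theta_t(u_t)-E_N\theta_t(u_t)$. Then $\norm{\xi_t}\to\norm{p}_2$ and $\norm{p\xi_t-\xi_t}\to0$, and $\norm{x\xi_t}\leq\norm{x}_2$ for $x\in N$. For $a\in A'$ the elements $\theta_t(a)$ and $\theta_t(u_t)$ commute, so
  \begin{equation}
    \norm{a\xi_t-\xi_ta}\leq2\norm{\theta_t(a)-a}_2\to0.
  \end{equation}
  Thus the net $p\xi_t$ satisfies \eqref{eq:criterion} for $A'$, and $A'$ is amenable relative to $N_{s^\perp}$. Letting $s$ run through $X$ and applying Lemma~\ref{lem:intersection} gives the first claim.

  If $X^\perp=\emptyset$, then $A'$ is amenable relative to $N_\emptyset$, which means that it is amenable. If $A'\prec N_X$, the same conclusion follows from Lemma~\ref{lem:intersection}, as $X\cap X^\perp=\emptyset$.
\end{proof}

\begin{lemma}\label{lem:closed}
  If $X$ is large, then $N_Xz_X$ is prime. If $X$ is closed, then
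  \begin{equation}
    A_X=N_Xz_Xz_{X^\perp}
  \end{equation}
  has support $X$ and commutant $A_{X^\perp}$, and $(A_X,A_{X^\perp})$ is a prime pair.
\end{lemma}

\begin{proof}
  For the first claim we may assume that $X=S$. Suppose that $Nz_S=A\otimes A'$ for two $\mathrm{II}_1$ factors. One of them, say $A'$, is non-amenable. Let $Z$ be the support of $A$, implemented by $(\psi,V)$. Both $Z$ and $Z^\perp$ are nonempty, by Proposition~\ref{prop:gap}. By \eqref{eq:commutant}, the algebras $VA'V^*$ and $VAV^*=\psi(A)VV^*$ have entries in $N_{Z\cup Z^\perp}$. They generate $VNV^*$, so $Nz_S\prec N_{Z\cup Z^\perp}$. Lemma~\ref{lem:fill}(2) now gives $S=Z\cup Z^\perp$, contradicting irreducibility.

  The second claim follows from the first and from Lemma~\ref{lem:fill}, applied to $X$ and to $X^\perp$.
\end{proof}

\begin{proposition}\label{prop:classification}
  Let $(A,A')$ be a prime pair over $N$, and let $X$ be the support of $A$. Then $X$ is large, and $A$ is equivalent to $N_Xz_Xz$, where $z$ is a central projection of $N_{X^\perp}$ such that $N_{X^\perp}z$ is a $\mathrm{II}_1$ factor. In particular, if $X$ is closed, then $A$ is equivalent to $A_X$.
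\end{proposition}

\begin{proof}
  Let $(\psi,V)$ implement $A\prec N_X$, with $\psi(A)\subseteq\MM_m(N_X)$. By \eqref{eq:commutant}, the commutant of $\psi(A)$ is $D=C\otimes N_{X^\perp}$, where $C$ is its commutant over $N_X$. The projection $f=VV^*$ lies in $D$, and $fDf=VA'V^*$ is a corner of $A'$. Hence the central support of $f$ in $D$ is a minimal central projection $z_1\otimes z$, and the factor $Cz_1\otimes N_{X^\perp}z$ is an amplification of $A'$. In particular, it is prime.

  If $N_{X^\perp}z$ were finite-dimensional, we would have $A'\prec N_X$, contrary to Proposition~\ref{prop:gap}. So $N_{X^\perp}z$ is a $\mathrm{II}_1$ factor, and by primeness $Cz_1$ is a matrix algebra. Let $c$ be a minimal projection of $Cz_1$, and put $g=c\otimes z$. The projections $f$ and $g$ have nonzero subprojections which are equivalent in $D$. Therefore $\psi(A)g$ is reflexive and equivalent to $A$.

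  The commutant of $\psi(A)g$ is $gDg=c\otimes N_{X^\perp}z$. The algebra $c\MM_m(N_X)c\otimes z$ commutes with $gDg$ and contains $\psi(A)g$. By reflexivity,
  \begin{equation}
    \psi(A)g=c\MM_m(N_X)c\otimes z.
  \end{equation}
  Thus $A$ is equivalent to $N_Xz_0z$, for a minimal central projection $z_0\in N_X$.

  Let $X_1,\dots,X_k$ be the irreducible components of $X$. The factor $N_Xz_0$ is a tensor product of factor summands of the $N_{X_i}$. By (a)--(c) of Section~\ref{sec:hecke}, each of these is either $\CC$, or $N_{X_i}z_{X_i}$ with $X_i$ large. As $A$ is a prime $\mathrm{II}_1$ factor, the second case occurs for exactly one $i$. Then $A\prec N_{X_i}$, so $X=X_i$ and $z_0=z_X$. Finally, if $X$ is closed, then $z=z_{X^\perp}$.
\end{proof}

\begin{proposition}\label{prop:ratios}
  Let $(A,A')$ and $(B,B')$ be prime pairs over $N$, where $A$ and $B$ have supports $X$ and $Y$.
  \begin{enumerate}
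  \item If $A\prec B$, then $X\subseteq Y$. Every element of $\QQ(A,B)$ has the form $\tau(f_1)/\tau(f_2)$, where $f_1$ and $f_2$ are minimal projections of $N_{X^\perp\cap Y}$.
  \item If $X\subseteq Y$ are closed and $X^\perp\cap Y=\{v\}$, then $\QQ(A,B)=\{1,q_v,q_v^{-1}\}$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (1) By Proposition~\ref{prop:classification} and Lemma~\ref{lem:invariance}, we may assume that $A=N_Xz_Xz$ and $B=N_Yz_Yz'$, with $z\in N_{X^\perp}$ and $z'\in N_{Y^\perp}$. Then $L(A,B)$ is an $N_X$-$N_Y$ subbimodule of $z_XL^2(N)$. Let $\HH$ be a nonzero finite subbimodule. By Lemma~\ref{lem:fill}, $X\subseteq Y$ and $\HH$ is contained in a multiple of $z_XL^2(N_Y)$. If $\HH$ is irreducible, it embeds in a single copy.

  The endomorphisms of $z_XL^2(N_Y)$ are given by the commutant of $N_Xz_X$ in $z_XN_Yz_X$. By Lemma~\ref{lem:fill}(2) this commutant is $z_XN_{X^\perp\cap Y}$. So the irreducible subbimodules are the spaces $fz_XL^2(N_Y)$, with $f$ a minimal projection of $N_{X^\perp\cap Y}$. Their dimensions over $N_Yz_Y$ are
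  \begin{equation}\label{eq:dimension}
    \tau(f)\,\tau(z_X)/\tau(z_Y).
  \end{equation}

  (2) We may take $A=A_X$ and $B=A_Y$. Since $Y^\perp\subseteq X^\perp$, we have $z_{Y^\perp}\leq z_{X^\perp}$. Also, $z_{Y^\perp}$ commutes with $N_Y$. Hence, for both minimal projections $f$ of $N_v$, the bimodule $fz_XL^2(N_Y)z_{Y^\perp}$ is contained in $L(A_X,A_Y)$. It is isomorphic to $fz_XL^2(N_Y)$. The claim now follows from \eqref{eq:dimension} and (a).
\end{proof}

We can now prove both parts of the Main Theorem.

\begin{theorem}\label{thm:single}
  Let $(W,S)$ be a right-angled Coxeter system, and let $q>0$ be a single parameter. Then $\QQ(\Nq(W))$ consists of integer powers of $q$, and it contains $q$ if $S$ has a visible generator.

  Consequently, if $(W,S)$ and $(W',S')$ are irreducible right-angled systems with visible generators, and $\Fq(W)$ is stably isomorphic to $\mathcal{M}_{q'}(W')$, then $q'=q^{\pm1}$.
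\end{theorem}

\begin{proof}
  For $Z\subseteq S$, the minimal projections of $N_Z$ are the tensor products of minimal projections associated to the irreducible components of $Z$. A component with at least two elements has at most one minimal projection. A one-element component has two, and the ratio of their traces is $q$. The first assertion thus follows from Proposition~\ref{prop:ratios} and Lemma~\ref{lem:closed}.

  In the situation of the second assertion, each of $q$ and $q'$ is an integer power of the other. Hence $\abs{\log q}=\abs{\log q'}$.
\end{proof}

In particular, if $W$ has a visible generator and $q\neq1$, then $\Fq(W)$ is not stably isomorphic to the group factor of any right-angled Coxeter group.

\begin{theorem}\label{thm:generic}
  Let $(W,S)$ and $(W',S')$ be generic right-angled Coxeter systems, with multiparameters $q$ and $q'$. Then $\Fq(W)$ and $\mathcal{M}_{q'}(W')$ are stably isomorphic if and only if there is an isomorphism of Coxeter systems $\varphi\colon S\to S'$ such that $q'_{\varphi(s)}\in\{q_s,q_s^{-1}\}$ for all $s\in S$.
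\end{theorem}

\begin{proof}
  If $\varphi$ exists, then $T_s\mapsto\pm T_{\varphi(s)}$, with suitable signs, defines an isomorphism. For the converse, we recover the system from its prime pairs. By a \emph{class} we mean the equivalence class of a member of a prime pair. By Lemma~\ref{lem:generic}(2) and Proposition~\ref{prop:classification}, a large set $X$ with $\abs{X}\leq9$ is the support of exactly one class, that of $A_X$.

  Let $R$ be a triple, and let $B$ be a class with support $Y$. We claim that
  \begin{equation}\label{eq:order}
    A_R\prec B\quad\Longleftrightarrow\quad R\subseteq Y.
  \end{equation}
  One implication is in Proposition~\ref{prop:ratios}. For the other, represent $B$ by $N_Yz_Yz$ as in Proposition~\ref{prop:classification}. The algebra $N_{Y^\perp}z$ is diffuse and is contained in $N_{R^\perp}$, so $z\leq z_{R^\perp}$. Thus $A_Rz=N_Rz_Rz$ is a corner of $A_R$, and it is contained in $N_Yz_Yz$. This proves \eqref{eq:order}.

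  Call a class $B$ minimal if it is the only class $A$ with $A\prec B$. Every support contains a triple, so by \eqref{eq:order} a minimal class is of the form $A_R$. Conversely, if $A\prec A_R$, then the support of $A$ is a large subset of $R$, so $A$ is equivalent to $A_R$. Hence the minimal classes correspond bijectively to the triples. Moreover, by \eqref{eq:order}, two triples $R_1$ and $R_2$ are joined if and only if $A_{R_1}\prec A_{R_2}'$.

  A stable isomorphism therefore induces a bijection between the triples of $S$ and those of $S'$, as in Lemma~\ref{lem:triples}. Let $\varphi$ be the resulting isomorphism of Coxeter systems. A large set is the union of its triples, so by \eqref{eq:order} a class with support $Y$ is sent to a class with support $\varphi(Y)$. In particular, $A_Y$ is sent to $A_{\varphi(Y)}$ for every large $Y$ with $\abs{Y}\leq9$.

  Given $v\in S$, choose $R\subseteq Y$ as in Lemma~\ref{lem:generic}(3). By Proposition~\ref{prop:ratios}(2),
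  \begin{equation*}
    \{1,q_v,q_v^{-1}\}=\QQ(A_R,A_Y)=\QQ(A_{\varphi(R)},A_{\varphi(Y)})=\{1,q'_{\varphi(v)},(q'_{\varphi(v)})^{-1}\}.\qedhere
  \end{equation*}
\end{proof}

\section{Arbitrary Coxeter systems}
\label{sec:general}

For a general Coxeter system the decomposition \eqref{eq:amalgam} is not available, and we are not able to list the pairs. Those with spectral gap can, however, be counted.

Let $M$ be a separable $\mathrm{II}_1$ factor. We call a reflexive subfactor $A\subseteq M$ with unit $1$ \emph{isolated} if there are positive integers $n$, $C$ and contractions $a_1,\dots,a_n\in A'$ such that
\begin{equation}\label{eq:isolated}
  \norm{x-E_A(x)}_2\leq C\sum_{j=1}^n\norm{xa_j-a_jx}_2\qquad\text{for all }x\in M.
\end{equation}

\begin{lemma}\label{lem:countable}
  The isolated subfactors of $M$ fall into countably many equivalence classes.
\end{lemma}

\begin{proof}
  Let $A_1$ and $A_2$ satisfy \eqref{eq:isolated} with the same $n$ and $C$, and with tuples $(a_j)$ whose corresponding entries are within $\eta$ in the $2$-norm. Denote the expectations by $E_1$ and $E_2$. By \eqref{eq:isolated}, each contraction in one of the two subfactors is within $2nC\eta$ of its expectation onto the other. So for every contraction $x\in M$ we have
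  \begin{equation*}
    \norm{E_1x-E_2x}_2^2=\langle E_1x-E_2E_1x,x\rangle+\langle E_2x-E_1E_2x,x\rangle\leq4nC\eta.
  \end{equation*}
  By \cite[Theorem 5.2]{PSS}, there is a universal $\delta>0$ with the following property. If $\norm{E_1x-E_2x}_2\leq\delta$ for all contractions $x$, then $A_1$ and $A_2$ have nonzero corners, in the sense of Section~\ref{sec:pairs}, which are conjugate by a partial isometry. Hence $A_1$ and $A_2$ are equivalent once $4nC\eta\leq\delta^2$. The lemma follows from the separability of $L^2(M)^{\oplus n}$.
\end{proof}

Now let $(W,S)$ be any Coxeter system, let $q\in[1/2,2]$ be a single parameter, and put $N=\Nq(W)$. A triple $F\subseteq S$ is \emph{free} if its three exponents are $\infty$. For such $F$ and $q$, the algebra $N_F$ is an interpolated free group factor \cite{Dyk}. In particular, it is non-amenable and full.

\begin{lemma}\label{lem:spectral}
  For a free triple $F$ there are a constant $C$ and unitaries $u_1,\dots,u_n\in N_F$ such that
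  \begin{equation*}
    \norm{x-E_{F^\perp}(x)}_2\leq C\sum_j\norm{xu_j-u_jx}_2\qquad\text{for all }x\in N.
  \end{equation*}
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lem:mackey} with $X=Y=F$. The group $W_F$ is infinite and irreducible, so its normalizer is $W_F\times W_{F^\perp}$ \cite{Deo}. The summands $\HH_d$ with $Z_d=F$ therefore add up to $L^2(N_F)\otimes L^2(N_{F^\perp})$. For all other $d$ the algebra $N_{Z_d}$ is amenable, so the sum of the remaining $\HH_d$ is weakly contained in the coarse $N_F$-bimodule.

  By \cite[Theorems 2.1 and 5.1]{Co76}, fullness and non-amenability provide finitely many unitaries of $N_F$ whose conjugation action has a spectral gap both on $L^2(N_F)\ominus\CC$ and on the coarse bimodule. It then has a spectral gap on $L^2(N)\ominus L^2(N_{F^\perp})$.
\end{proof}

\begin{theorem}\label{thm:general}
  Let $(W,S)$ be a Coxeter system. Suppose that there are a free triple $R$ and generators $v\in R^\perp$ and $w$, with $m(w,s)=\infty$ for all $s\in R\cup\{v\}$. Suppose moreover that each of $R$ and $Y=R\cup\{v,w\}$ is an intersection of sets $F^\perp$, where the $F$ are free triples.

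  Then $\Nq(W)$ is a $\mathrm{II}_1$ factor for all $q\in[1/2,2]$, and each isomorphism class occurs for only countably many such $q$. In particular, these factors form a continuum of isomorphism classes.
\end{theorem}

\begin{proof}
  Let $X$ be $R$ or $Y$. It is large and right-angled. The growth series of $W_X$ dominates that of $W_R$, whose radius of convergence is $1/2$. Hence $N_X$ is a $\mathrm{II}_1$ factor \cite[Theorem 5.3]{Gar}.

  Write $X=\bigcap_iF_i^\perp$. Then $E_X$ is the product of the commuting projections $E_{F_i^\perp}$. By Lemma~\ref{lem:spectral}, the algebra $A=N_X$ satisfies \eqref{eq:isolated}, with all the $a_j$ in the algebras $N_{F_i}\subseteq A'$. It follows that $A''=A$. So the centers of $A'$ and of $N$ are contained in $A\cap A'=\CC$. Thus $N$ is a factor, and $N_R$ and $N_Y$ are isolated subfactors.

  By Lemma~\ref{lem:fill}(2), applied in the right-angled system $(W_Y,Y)$, we have $N_R'\cap N_Y=N_v$. The two minimal projections $f$ of $N_v$ give irreducible $N_R$-$N_Y$ subbimodules $fL^2(N_Y)$ of $L^2(N)$, of dimensions $\tau(f)$. Therefore $q\in\QQ(N_R,N_Y)$.

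  By Lemmas~\ref{lem:invariance} and \ref{lem:countable}, the union of the sets $\QQ(A,B)$ over all isolated subfactors of a separable $\mathrm{II}_1$ factor $M$ is countable. It contains every $q\in[1/2,2]$ with $\Nq(W)\isom M$.
\end{proof}

The hypothesis of Theorem~\ref{thm:general} holds for almost every Coxeter system, in the following sense. Choose the exponents between $n$ generators independently, from any fixed distribution giving positive probability to both $2$ and $\infty$. With probability tending to $1$, every prescription of exponents in $\{2,\infty\}$ towards at most $11$ given generators is realized by a further generator. We can then find $R$, $v$ and $w$. The proof of Lemma~\ref{lem:generic}(1) shows that for $X\in\{R,Y\}$ and $s\notin X$ there is a free triple joined to $X$ but not to $\{s\}$, which gives the condition on intersections.

\section{Final remarks}
\label{sec:final}

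Some condition on $W$ is necessary in the Main Theorem. As observed in \cite[Section 6]{Gar}, Dykema's results \cite{Dyk} apply when $W$ is a free product of finite right-angled Coxeter groups, with at least three generators. They identify $\Fq(W)$ as an interpolated free group factor. By \cite{OAI}, this factor is independent of $q$.

The condition also cannot be replaced by the mere presence of a subdiagram. Start with any right-angled system, and replace each generator by a free triple. For $q\in[1/2,2]$ the Hecke-von Neumann algebra of the new system is a graph product of interpolated free group factors. Again by \cite{OAI}, it does not depend on $q$.

Theorem~\ref{thm:generic} has a consequence for buildings. Let $G$ be a closed group of type-preserving automorphisms acting strongly transitively on a thick locally finite right-angled building of type $(W,S)$, whose $s$-panels have $q_s+1$ chambers. Let $B$ be the stabilizer of a chamber. The commutant of $G$ on $\ell^2(G/B)$ is $\Nq(W)$. If $S$ is large, the von Neumann algebra generated by $G$ has a single summand of type $\mathrm{II}_\infty$ \cite[Corollary B]{RS}, and this summand is an amplification of $\Fq(W)$. Such a building is determined by its type and the numbers $q_s$ \cite{HP}. Hence, among buildings of generic type, the isomorphism class of this one factor determines the building.

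We have not decided the dependence on $q$ for every Coxeter group. A word hyperbolic right-angled Coxeter group has no joined triples, so our invariant says nothing about it. We also do not know whether the countable fibers in Theorem~\ref{thm:general} are always of the form $\{q,q^{-1}\}$.

\end{document}
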